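\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\BCut}{\textsf{BalCutPrune}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\tilde O}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\polylog}{polylog}

\title{Deterministic Balanced Cut in Polylogarithmic Depth\\ with Applications to Expander Decomposition and Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

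\begin{document}
\maketitle

\begin{abstract}
The \BCut{} problem asks for a small cut in a graph that either is balanced, or has an expander as its larger side. Chuzhoy, Gao, Li, Nanongkai, Peng and Saranurak solved it deterministically with approximation factor $(\log m)^{O(1/\epsilon^2)}$ in time $O(m^{1+\epsilon})$. For every fixed $\epsilon>0$, we give a deterministic algorithm with approximation factor $O(\sqrt{\log m})$, work $O(m^{1+\epsilon})$, and \emph{polylogarithmic depth}. It allows edge capacities and vertex weights, it outputs the induced expander, and its cost is independent of the conductance parameter.

As consequences, we obtain deterministic algorithms with the same work and depth for expander decomposition, for congestion approximators of polylogarithmic quality, and for approximate maximum flow in undirected graphs. The main ingredient is a deterministic parallel cut player, which is built from a sampling procedure for sparse matrices that certifies its own error.
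\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with edge capacities $c$ and vertex weights $\mu\ge 0$. Write $c(A,B)$ for the capacity between $A$ and $B$, and $\partial S=c(S,\ol S)$. We call $G$ a \emph{$(\phi,\mu)$-expander} if $\partial S\ge\phi\min\{\mu(S),\mu(\ol S)\}$ for all $S\subseteq V$. When $\mu$ is the degree, this says that $G$ has conductance at least $\phi$. Many fast graph algorithms repeatedly split a graph along a small balanced cut until a large expander appears. Chuzhoy, Gao, Li, Nanongkai, Peng and Saranurak \cite{CGL} formalized one such step for unit capacities and $\mu=\deg$.

\begin{defn}[\BCut{} problem]
Given $G$, $\mu$ and $\phi>0$, an $\alpha$-approximate solution is a partition $(A,B)$ of $V$, with $B$ possibly empty, such that $c(A,B)\le\alpha\phi\,\mu(V)$ and either
\begin{enumerate}
\item \textbf{(Cut)} $\mu(A),\mu(B)\ge\mu(V)/3$; or
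\item \textbf{(Prune)} $\mu(A)\ge\mu(V)/2$ and $G[A]$ is a $(\phi,\mu)$-expander.
\end{enumerate}
\end{defn}

The main theorem of \cite{CGL} is a deterministic algorithm with $\alpha=(\log m)^{r^2}$ and running time $m^{1+O(1/r)+o(1)}(\log m)^{O(r^2)}$. Li and Saranurak \cite{LS} extended the approach to weighted graphs. Chuzhoy \cite{Chu} obtained $\alpha=(\log n)^{8+o(1)}$ for unweighted graphs in time $m^{1+o(1)}/\phi$, or in time $m^{1+o(1)}$ if the expander is only required to exist. These algorithms are sequential. The deterministic distributed algorithm of Chang and Saranurak \cite{CS} loses factors $n^{o(1)}$ in both the conductance and the number of rounds.

More is known with randomization. The best polynomial-time factor for balanced cut is the $O(\sqrt{\log n})$ of Arora, Rao and Vazirani \cite{ARV}. Building on \cite{AK}, Sherman \cite{She09} attained it with $\tO(n^\epsilon)$ maximum flows, and Kolmogorov \cite{Kol} showed how to run these flows in parallel. Very recently, Henzinger, M\"unk and R\"acke \cite{HMR} added a guarantee of the (Prune) type, with factor $O(\sqrt{\log n/\epsilon})$ and expected time $\tO(m+n^{1+\epsilon})$. Randomized parallel algorithms are known for approximate maximum flow \cite{AKL} and for expander decomposition \cite{CMPS}. We are not aware of a deterministic algorithm for either of these two problems that has polylogarithmic depth and close to linear work.

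\subsection{Our Results}

Throughout, $m$ counts the edges and the vertices of the input graph. We assume that $\phi$ and all nonzero capacities and weights lie between $m^{-O(1)}$ and $m^{O(1)}$.

\begin{theorem}[Main Result]\label{thm:main}
For every fixed $\epsilon>0$, there is a deterministic PRAM algorithm that solves \BCut{} with $\alpha=O(\sqrt{\log m})$, using $O(m^{1+\epsilon})$ work and $\polylog m$ depth. Its output satisfies the stronger bound $c(A,B)\le\alpha\phi\,\mu(B)$, and in the (Prune) case $\mu(A)\ge 2\mu(V)/3$.
\end{theorem}

On one processor the running time is $O(m^{1+\epsilon})$, so the theorem also improves the sequential approximation factors of \cite{CGL,Chu} in this time regime; see Table~\ref{tab}. The constant in $\alpha$ depends on $\epsilon$, and it grows much faster than the $\epsilon^{-1/2}$ of the randomized algorithms.

\begin{table}[h]
\centering\small
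\begin{tabular}{|l|c|c|c|c|}
\hline
Reference & Factor & Work & Depth & Deterministic\\ \hline\hline
\cite{CGL} & $(\log m)^{O(1/\epsilon^2)}$ & $O(m^{1+\epsilon})$ & sequential & yes\\ \hline
\cite{Chu} & $(\log n)^{8+o(1)}$ & $m^{1+o(1)}/\phi$ & sequential & yes\\ \hline
\cite{HMR} & $O(\sqrt{\log n})$ & $\tO(m+n^{1+\epsilon})$ & sequential & no\\ \hline
Theorem~\ref{thm:main} & $O(\sqrt{\log m})$ & $O(m^{1+\epsilon})$ & $\polylog m$ & yes\\ \hline
\end{tabular}
\caption{Algorithms that return a balanced cut or a large induced expander, for fixed $\epsilon>0$.}\label{tab}
\end{table}

\subsection{Applications}

\begin{theorem}\label{thm:apps}
For every fixed $\epsilon>0$, each of the following can be computed deterministically with $O(m^{1+\epsilon})$ work and $\polylog m$ depth:
\begin{enumerate}
\item an $O(\sqrt{\log m})$-approximate sparsest or lowest-conductance cut, and a $\frac14$-balanced cut whose capacity is $O(\sqrt{\log m})$ times that of the best $\frac13$-balanced cut;
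\item a partition of $V$ into induced $(\phi,\mu)$-expanders that cuts capacity $O(\phi\log^{3/2}m)\,\mu(V)$;
\item a congestion approximator of quality $\polylog m$;
\item a $(1+\eta)$-approximate maximum $s$-$t$ flow and minimum $s$-$t$ cut, for any $\eta\ge1/\polylog m$.
\end{enumerate}
\end{theorem}

\subsection{Techniques}

\paragraph{A Batched Cut-Matching Game.}
We use the following variant of the game of Khandekar, Rao and Vazirani \cite{KRV}. There are $N$ terminals, where $N$ is even. In a round, the cut player presents a batch of bisections. For each of them, the matching player returns a matching across it that leaves at most $\beta N$ terminals unmatched. Let $\partial_MS$ be the number of pairs of a matching $M$ that are separated by $S$.

\begin{theorem}\label{thm:player}
For every small $\delta>0$ there are constants $\beta\in(0,1)$, $C\ge 1$ and $N_0$, and a deterministic cut player with the following guarantee for even $N\ge N_0$. It presents $N^{O(\delta)}$ bisections in $O(\log N)$ rounds, using $N^{1+O(\delta)}$ work and $\polylog N$ depth. It then outputs $\kappa:[N]\to[0,C]$ with $\kappa([N])\le N/32$, such that
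\[
|S|\le\kappa(S)+C\sqrt{\log N}\,\max_M\partial_MS\qquad\text{whenever }|S|\le 3N/4.
\]
The maximum is over all matchings returned during the game.
\end{theorem}

The player follows the matrix multiplicative weights method \cite{AK,She09}. The function $\kappa$ records fake edges, which are also used in \cite{CGL,HMR}. Two randomized steps of the method must be replaced.

\paragraph{Certified Sampling.}
The first step is the random projection of a heat kernel. We instead maintain a sparse factorization of the kernel and repeatedly subsample its columns. To recognize a good sample, we bound its error matrix by a diagonal matrix. This is done by alternately squaring the error and splitting its index set into $N^{\Omega(\delta)}$ classes. The squaring is derandomized as in \cite{RV}, and the nested classes resemble the hierarchies of \cite{GKS,CGL}. For a different approach to deterministic sparsification, in dense graphs, see \cite{LV}.

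\paragraph{Chaining by a Stationary Walk.}
The second step is the chaining of matchings along random directions \cite{ARV,She09}. We use an explicit Markov chain on pairs consisting of a terminal and a direction, in the spirit of lifted chains \cite{CLP}. Its stationarity takes the place of measure concentration. It also yields a demand graph of degree one, which keeps the number of rounds logarithmic.

\paragraph{Flows.}
The matching player computes fair cuts \cite{LNPS} from a congestion approximator, by a variant of the algorithm of Li and Li \cite{LL}. We build the approximator with the bottom-up method of Li, Rao and Wang \cite{LRW}, driven by our cut player. Fake edges are removed by trimming \cite{SW}. We prove the versions of these tools that we need.

\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:flow} contains the flow routines, and Section~\ref{sec:sample} the sampling procedure. Theorems~\ref{thm:player}, \ref{thm:main} and~\ref{thm:apps} are proved in Sections~\ref{sec:player}, \ref{sec:main} and~\ref{sec:apps}. Section~\ref{sec:open} lists what remains open.

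\section{Preliminaries}\label{sec:prelim}

Sorting, prefix sums, spanning forests and subtree sums take near-linear work and polylogarithmic depth deterministically \cite{JaJa}. All our algorithms are deterministic and have polylogarithmic depth, so we state only their work. Numbers are stored with $O(\log m)$ bits. The estimates tolerate inverse-polynomial rounding errors, which we suppress.

Constants may depend on a small parameter $\delta$, but the constant in an exponent $O(\delta)$ is absolute. In Sections~\ref{sec:sample} and~\ref{sec:player}, the dimensions $n$ and $N$ are large in terms of all constants, and all inputs have size polynomial in the dimension.

A nonnegative matrix is \emph{substochastic} if all its row and column sums are at most $1$. A nonnegative matrix with row sums at most $a$ and column sums at most $b$ has spectral norm at most $\sqrt{ab}$. We write $J$ for the orthogonal projection onto constant vectors, and $A[U]$ for $A$ with the rows and columns outside $U$ set to zero. The \emph{degree} of a Laplacian is its largest diagonal entry.

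A multiset $\Omega\subseteq\{\pm1\}^n$ is \emph{$(k,\rho)$-biased} if every product of between $1$ and $k$ distinct coordinates has mean at most $\rho$ in absolute value. We call its elements \emph{seeds}.

\begin{fact}[\cite{NN,AGHP}]\label{fact:bias}
There is a $(k,\rho)$-biased multiset whose size is a power of two and is $O((k\log n/\rho)^2)$. Each coordinate of each seed is computable in time polynomial in $k$ and $\log(n/\rho)$.
\end{fact}

\begin{fact}[\cite{GG,Gil}]\label{fact:exp}
On any number of vertices there is an explicit regular multigraph of constant degree whose walk matrix $Y$ satisfies $\|Y-J\|\le1/2$. For a stationary walk $\omega_1,\dots,\omega_d$ on it and a function $f$ with values in $[0,1]$, the probability that $\frac1d\sum_if(\omega_i)>\E f+\theta$ is $O(e^{-\Omega(\theta^2d)})$.
\end{fact}

Powering gives a symmetric stochastic matrix with $\|Y-J\|\le\lambda$ and $\lambda^{-O(1)}$ nonzeros per row, for any $\lambda\le 1/2$. We call it a \emph{$\lambda$-mixer}.

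\section{Flow or Cut: Tools for the Matching Player}\label{sec:flow}

For vertex weights $\ell\ge0$, let $\|S\|_\ell=\partial S+\ell(S)$.

\begin{defn}
A family $\mathcal F$ of vertex sets is an \emph{approximator of quality $q$ for $(G,\ell)$} if every $S\subseteq V$ has a representation $\one_S=\sum_{F\in\mathcal F}\lambda_F\one_F$ with $\sum_F|\lambda_F|\,\|F\|_\ell\le q\|S\|_\ell$. It is \emph{good} if $q\le\polylog m$ and each vertex lies in at most $\polylog m$ sets.
\end{defn}

For $\ell=0$ this is a congestion approximator: if a demand $b$ satisfies $|b(F)|\le\partial F$ on $\mathcal F$, then $|b(S)|\le q\,\partial S$ for all $S$. We write $\dv f(v)$ for the net flow out of $v$. In this section the work of every algorithm is the size of its input graph times $\polylog m$.

\begin{lemma}\label{lem:fair}
Given a good approximator for $(G,0)$, vertices $s,t$, and $\eta\ge1/\polylog m$, we can compute a feasible $s$-$t$ flow and an $s$-$t$ cut, such that every cut edge carries at least a $1-\eta$ fraction of its capacity out of the side of $s$.
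\end{lemma}

\begin{proof}
We first describe a routine in the style of \cite{She13}. It receives arc capacities $r\le3c$, a demand $b$ with $b(V)=0$, and an accuracy $\eta'$. It returns either a set $X$ with $b(X)>r(X,\ol X)$, or an arc flow $0\le g\le r$ with $|(b-\dv g)(X)|\le\eta'\partial X$ for all $X$.

If $|b(F)|>3\partial F$ for some $F\in\mathcal F$, return $F$ or its complement. Otherwise run multiplicative weights on the constraints $\pm(b-\dv g)(F)/\partial F\le0$, for the sets with $\partial F>0$. Their width is at most $6$. A weighted sum of constraints reads $\langle p,b-\dv g\rangle\le0$ for a vertex potential $p$. The best response saturates exactly the arcs along which $p$ decreases. If it violates this inequality, then integration over thresholds shows that some set $\{p>x\}$ is the required $X$. If this never happens, the average of $\tO((q/\eta')^2)$ responses violates each constraint by at most $\eta'/q$, and it is the required $g$.

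In particular, a demand with $|b(X)|\le\eta'\partial X$ for all $X$ can be routed exactly with congestion $3\eta'$. Apply the routine to $b/\eta'$ with $r=c$ and accuracy $1/2$; it cannot return a set. Repeat on the rescaled residual $O(\log m)$ times, and route what is left on a spanning forest.

Now let $\eta'$ be a small constant times $\eta/\log m$. We maintain an antisymmetric $s$-$t$ flow $f$, an $s$-$t$ cut $S$, and a threshold $\theta$, starting from $f=0$, $S=\{s\}$ and $\theta=1$. Put
\[
r(u,v)=\max\{0,\theta c(u,v)-f(u,v)\},\qquad\Delta=r(S,\ol S).
\]
While $\Delta>0$, let $r'$ be $r$ without the arcs entering $S$, and call the routine with $r'$ and $b=\frac\Delta2(\one_s-\one_t)$. We add one more constraint, $(b-\dv g)(S)/\Delta\le0$. Its width is at most $1$, since $0\le\dv g(S)\le\Delta$.

Suppose that a set $X$ is returned. It is an $s$-$t$ cut with $r'(X,\ol X)<\Delta/2$. By submodularity, one of $S\cap X$ and $S\cup X$ has outgoing $r'$-capacity at most $3\Delta/4$. No deleted arc leaves either set, so replacing $S$ by the better one reduces $\Delta$ by a factor $3/4$.

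Suppose that a flow $g$ is returned. By the added constraint, it sends at least $\Delta/4$ out of $S$. Route $b-\dv g$ with congestion $3\eta'$, add both flows to $f$, and decrease $\theta$ by $3\eta'$. On each arc leaving $S$, the new value of $r$ is at most $r-g$. Again $\Delta$ drops by a factor $3/4$.

After $i$ iterations, $|f|\le(1+3i\eta')c$ and $\theta\ge1-3i\eta'$, so $r\le3c$ throughout. After $O(\log m)$ iterations, $\Delta\le\eta'\min_ec_e$, and so $f\ge(\theta-\eta')c$ on all arcs leaving $S$. Scaling $f$ down to be feasible completes the proof.
\end{proof}

Call a bipartition of $V$ \emph{$\ell$-fair} if, for each of its sides $A$ and every $X\subseteq A$,
\begin{equation}\label{eq:fair}
c(X,\ol A)\le2c(X,A\setminus X)+4\ell(X).
\end{equation}
Taking $X=A$ shows that its capacity is at most $4\ell(A)$.

\begin{cor}\label{cor:supply}
Given a good approximator for $(G,\ell)$, a function $h$ with $|h|\le\ell$, and $1/\polylog m\le\eta\le1$, we can compute an $\ell$-fair partition $(R,U)$ and a feasible flow $f$ in $G$ such that $|\dv f|\le3\ell$, $\dv f\le h+\eta\ell$ on $R$, and $\dv f\ge h-\eta\ell$ on $U$. Moreover, $h(R)+\eta\ell(R)\ge0$, and
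\begin{equation}\label{eq:sink}
c(X,R)\le2c(X,U\setminus X)-2h(X)+2\eta\ell(X)\qquad\text{for all }X\subseteq U.
\end{equation}
\end{cor}

\begin{proof}
Join each vertex to a new source $s$ with capacity $\max\{h,0\}+\eta\ell$, and to a new sink $t$ with capacity $\max\{-h,0\}+\eta\ell$. For $X\subseteq V$, the cut $X$ now has capacity $\|X\|_\ell$, and the cut $X\cup\{s\}$ has capacity $\partial X+\ell(V)$, both up to factors $O(1/\eta)$. The other cuts are complements of these. Hence adding $\{s\}$ and $V\cup\{s,t\}$ to the family gives a good approximator for the new graph with zero vertex weights.

Apply Lemma~\ref{lem:fair} with $\eta/2$. Let $R\subseteq V$ be the source side, and restrict the flow to $G$. The edges from $R$ to $t$ and from $s$ to $U$ are nearly saturated, which gives the bounds on $\dv f$. Every edge from $R$ to $U$ is at least half saturated. So for $X\subseteq U$ we have $\dv f(X)\le c(X,U\setminus X)-\frac12c(X,R)$, which gives \eqref{eq:sink}. Symmetrically, $c(X,U)\le2c(X,R\setminus X)+2h(X)+2\eta\ell(X)$ for $X\subseteq R$. The remaining claims follow from these two inequalities.
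\end{proof}

The last tool extracts the endpoints of a path decomposition. It derandomizes the shortcutting idea of \cite{AKL}.

\begin{lemma}\label{lem:decomp}
Given a polynomially bounded integral flow, we can compute an integral flow on at most as many new arcs, with the same divergence, in which no vertex has both incoming and outgoing arcs. The total weight of arcs crossing any cut does not increase.
\end{lemma}

\begin{proof}
In a round, each arc picks one of its endpoints. At each vertex $v$, merge the prefix sums of the incoming and of the outgoing arcs that picked $v$, pairing as much weight as possible. Replace each paired portion of $(u,v),(v,w)$ by an arc $(u,w)$, and delete loops. This preserves the divergence, and increases neither the number of arcs nor the weight crossing a cut.

Let $\Phi$ be the sum over all vertices of the smaller of the incoming and the outgoing weight. A round decreases $\Phi$ by at least the paired weight. If the choices are $(2,1/6)$-biased, two given arcs at $v$ both pick $v$ with probability at least $1/8$. Fixing a maximum pairing of flow units at each vertex, we see that the best seed pairs weight at least $\Phi/8$. Thus $\Phi=0$ after $O(\log m)$ rounds.
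\end{proof}

\section{Deterministic Sampling of Sparse Matrices}\label{sec:sample}

This section proves the following theorem. It selects about a $1/s$ fraction of a family of matrices, and compensates with the weight $s$.

\begin{theorem}\label{thm:sample}
For every $\delta>0$ there is $\gamma>0$ for which the following holds, where $s$ is the power of two in $[n^\gamma,2n^\gamma)$. We are given symmetric nonnegative $n\times n$ matrices $(A_a)_{a\in I}$, and vectors $p_a\ge A_a\one$ with $p_a\le n^{-\delta}$ and $\sum_ap_a\le1$ entrywise. We are also given two nonnegative cost functions on $I$. If the input has size $z$, then with $(n+z)n^{O(\delta)}$ work we can compute sets $T_1,\dots,T_s\subseteq I$ and $U_1,\dots,U_s\subseteq[n]$ such that:
\begin{enumerate}
\item[(a)] $\big\|s\sum_j\sum_{a\in T_j}A_a[U_j]-\sum_{a\in I}A_a\big\|\le n^{o(1)}/s$;
\item[(b)] $s^2\sum_{a\in T_j}p_a(v)\le\sum_{a\in I}p_a(v)+1/s$ for all $j$ and all $v\in U_j$;
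\item[(c)] under each cost function, every $T_j$ costs at most $8/s^2$ times as much as $I$.
\end{enumerate}
\end{theorem}

We first record a consequence.

\begin{cor}\label{cor:sparse}
For every $\delta>0$ there is $\gamma\in(0,\delta]$ for which the following holds. Given a substochastic matrix $X$ with at most $n$ rows and columns and $z$ nonzeros, we can compute with $(n+z)n^{O(\delta)}$ work a substochastic $\tilde X$ with $O(n^\delta)$ nonzeros in each row and column, such that $\|X-\tilde X\|\le n^{-\gamma}$. For square $X$, we can approximate in the same way any convex combination of the powers $X^t$ with $t\le\polylog n$.
\end{cor}

\begin{proof}
Take $s$ from Theorem~\ref{thm:sample} for dimension $2n$. Delete the entries below $n^{-2}$, and multiply $X$ by $1-s^{-1/2}$. Call a nonzero entry small if it is at most $(2n)^{-\delta}$. Apply the theorem to the small entries, each viewed as a symmetric pair of entries of $\left(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\right)$, with $p_a=A_a\one$. Each small entry disappears or grows by a factor of at least $s$. By (b), row and column sums grow by at most $1/s$. After $O(1)$ repetitions no small entry remains, the matrix is still substochastic, and the total error is $n^{-\Omega(1)}$.

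For powers, alternate multiplication by $\tilde X$ with sparsification, and sparsify the final combination. All norms are at most $1$, so the errors add up.
\end{proof}

\subsection{Balanced Colorings and Sparse Products}

The next lemma fixes colors one bit at a time, as in \cite{BR,MNN}.

\begin{lemma}\label{lem:color}
Let $K\le n^{O(1)}$ be a power of two. Given nonnegative vectors on a common ground set, with total input size $z$, we can find with $\tO(z)$ work a $K$-coloring of the ground set in which each given vector $p$ has weight at most $n^{o(1)}(\|p\|_\infty+\|p\|_1/K)$ on each color.
\end{lemma}

\begin{proof}
Sort the support of each $p$ by decreasing weight and cut it into blocks of $K$ elements. The block maxima sum to at most $\|p\|_\infty+\|p\|_1/K$. So it is enough that each block has $n^{o(1)}$ elements of each color.

Let $k=\lceil\log\log n\rceil$. Let $\Phi$ count, over all blocks, the $k$-subsets that agree on all color bits chosen so far. Initially $\Phi\le zK^{k-1}$. If the next bits are $(k,2^{-k}/\log n)$-biased, a $k$-subset agrees on them with probability at most $2^{1-k}(1+1/\log n)$. Try all $\polylog n$ seeds and keep the best. After $\log K$ bits, $\Phi=O(z)$. If a block has $x\ge k$ elements of one color, then $(x/k)^k\le\Phi$, so $x\le n^{o(1)}$.
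\end{proof}

\begin{lemma}\label{lem:product}
Let $(w_e)_{e\in I}$ and $(w_{e'})_{e'\in I'}$ be lists of positive weights, each with sum at most $\theta$, and let $\lambda\le1/2$. With $\tO((|I|+|I'|)\lambda^{-O(1)})$ work we can compute a nonnegative matrix $X$ with row sums at most $\theta w_e$ and column sums at most $\theta w_{e'}$, such that for all $f,f'$,
\[
\Big|f^\top Xf'-\sum_ew_ef_e\sum_{e'}w_{e'}f'_{e'}\Big|\le3\lambda\theta\,\|f\|_w\|f'\|_w,\qquad\text{where }\|f\|_w^2=\sum_ew_ef_e^2.
\]
\end{lemma}

\begin{proof}
Take $R=\lceil(|I|+|I'|)/\lambda^2\rceil$ slots for each list. Give $\lfloor Rw_e/\theta\rfloor$ slots to $e$, and leave the rest empty. Let $X_{ee'}$ be $\theta^2/R$ times the weight of a $\lambda$-mixer between the slots of $e$ and those of $e'$. The bounds on the sums are immediate. Replacing the mixer by $J$ changes $f^\top Xf'$ by at most $\lambda\theta\|f\|_w\|f'\|_w$, and yields the product of the two sums with rounded weights. Rounding removes weight at most $\lambda^2\theta$ from a list. By Cauchy--Schwarz, it changes $\sum w_ef_e$ by at most $\lambda\sqrt\theta\|f\|_w$, and the sum itself is at most $\sqrt\theta\|f\|_w$ in absolute value.
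\end{proof}

\subsection{Certifying a Sample}

Let $r=\lceil4/\delta\rceil$. Call random variables $\xi_a:\Omega\to[-1,1]$ \emph{admissible} if every product of at most $2^{r+1}$ of them, in which some variable occurs exactly once, has mean at most $n^{-\delta}$ in absolute value.

\begin{lemma}\label{lem:cert}
For every $\delta>0$ there is $\gamma_0\in(0,\delta]$ for which the following holds. Given matrices as in Theorem~\ref{thm:sample} and admissible variables, we can compute with $(n+z)n^\delta|\Omega|$ work numbers $b_v(\omega)\ge0$ such that $\E b_v\le n^{-\gamma_0}$ for every $v$, and
\[
\Big|\sum_a\xi_a(\omega)\,x^\top A_ax\Big|\le\sum_vb_v(\omega)x_v^2\qquad\text{for all }\omega\in\Omega,\ x\in\R^n.
\]
\end{lemma}

\begin{proof}
Set $\eta_j=n^{-2^{j+1}\gamma_0}$, so that $\eta_{j+1}=\eta_j^2$, and let $\lambda=\eta_{r+1}$. Let $K$ and $B$ be $n^{\delta/4}$ and $1/\lambda$, rounded up to powers of two. Choose $\gamma_0$ so small that the quantities $B^{O(2^r)}$ below are at most $n^{\delta/4}$. Using Lemma~\ref{lem:color}, divide the variables into $B$ \emph{buckets}, so that the matrices in one bucket have total weight at most $n^{o(1)}/B$ in each row and column.

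\paragraph{The Invariants.}
We construct random matrices $A^{(0)},\dots,A^{(r)}$, not necessarily symmetric. Let $k=2^j$. The matrix $A^{(j)}$ is given by a list of \emph{terms} that does not depend on $\omega$. A term $e$ contributes $w_em_e$ to an entry $(u_e,v_e)$. Here $w_e>0$ is its weight, and $m_e$ is a product of $k$ variables from distinct buckets. The sequence of these buckets is the \emph{type} of $e$, and one of the $k$ variables is its \emph{mark}. We maintain three properties.
\begin{enumerate}
\item[(I1)] The indices are partitioned into classes of size at most $n^{o(1)}(1+n/K^j)$, and $u_e,v_e$ always lie in the same class.
\item[(I2)] In each row and each column, the terms of one type weigh at most $n^{o(1)}B^{-k}$.
\item[(I3)] In each column, the terms with one mark weigh at most $n^{-\delta+o(1)}$.
\end{enumerate}
They hold for $A^{(0)}=\sum_a\xi_aA_a$, with a single class. We now pass from level $j$ to level $j+1$.

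\paragraph{Heavy Bundles.}
A \emph{bundle} consists of all terms with a given row, column and type. It is \emph{heavy} if its weight $W$ is at least $B^{-k}/K$, and \emph{light} otherwise. Let $Z=\sum w_em_e$ be the value of a heavy bundle. We have $|\E m_em_{e'}|\le n^{-\delta}$ unless the mark of $e$ is a factor of $m_{e'}$. By (I3),
\[
\E Z^2\le n^{-\delta}W^2+kn^{-\delta+o(1)}W\le\lambda^2W^2.
\]
Bound the contribution $Zx_ux_v$ to the quadratic form by $|Z|(x_u^2+x_v^2)/2$. By (I2), the heavy bundles together give each $x_v^2$ a coefficient of mean at most $n^{o(1)}\lambda$.

Let $A^\circ$ consist of the light bundles. If $j=r$, the classes have size $n^{o(1)}$. The absolute row and column sums of $A^\circ$ are then at most $n^{o(1)}/K\le n^{o(1)}\lambda$, and we stop.

\paragraph{Light Bundles.}
Let $j<r$. Color the indices with $K$ colors by Lemma~\ref{lem:color}. The input vectors are the indicators of the classes and, for each row $u$ and type $\tau$, the weights of the light bundles $(u,\cdot,\tau)$. Consider the light terms in row $u$ that have type $\tau$ and a column of color $i$. This list weighs at most $\theta=n^{o(1)}B^{-k}/K$. Summing over it, define
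\[
S_{ui\tau}=\sum w_em_ex_{v_e},\qquad R_{ui\tau}=\sum w_ex_{v_e}^2.
\]
Then $S_{ui\tau}^2\le\theta R_{ui\tau}$, and $\sum_{u,i,\tau} R_{ui\tau}\le n^{o(1)}|x|^2$ by (I2). Cauchy--Schwarz gives
\[
|x^\top A^\circ x|\le\eta_j|x|^2+\frac{|A^\circ x|^2}{\eta_j},\qquad
|A^\circ x|^2\le K\sum_{u,i}\sum_{\tau,\tau'}S_{ui\tau}S_{ui\tau'}.
\]
A type shares a bucket with at most $k^2B^{k-1}$ types. Such pairs $\tau,\tau'$ contribute at most $K\theta k^2B^{k-1}\sum R_{ui\tau}\le n^{o(1)}\lambda|x|^2$.

For every other pair, apply Lemma~\ref{lem:product} to the two lists. Taking $f_e=m_ex_{v_e}$, we see that the errors total at most $3\lambda\theta KB^k\sum R_{ui\tau}\le n^{o(1)}\lambda|x|^2$. Each nonzero $X_{ee'}$ becomes a term of $A^{(j+1)}$, with position $(v_e,v_{e'})$, weight $KX_{ee'}$, product $m_em_{e'}$, type $\tau\tau'$, and the mark of $e'$.

Both $v_e$ and $v_{e'}$ lie in the class of $u$ and have color $i$. So (I1) holds once the classes are split by color. For a fixed partner type, the new terms arising from $e$ weigh at most $K\theta w_e=n^{o(1)}B^{-k}w_e$, and likewise for $e'$. This proves (I2). Summing over the at most $B^k$ partner types proves (I3).

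\paragraph{Summing Up.}
We have computed coefficients $b_v^{(j)}\ge0$ with
\[
|x^\top A^{(j)}x|\le\sum_vb_v^{(j)}x_v^2+\frac{|x^\top A^{(j+1)}x|}{\eta_j},\qquad
\E b_v^{(j)}\le\eta_j+\frac{n^{o(1)}\lambda}{\eta_j}\le n^{o(1)}\eta_j,
\]
where $A^{(r+1)}=0$. Let $b_v=\sum_jb_v^{(j)}/(\eta_0\cdots\eta_{j-1})$. Since $\eta_0\cdots\eta_{j-1}=\eta_j/\eta_0$, we get $\E b_v\le n^{o(1)}\eta_0\le n^{-\gamma_0}$. Each level multiplies the number of terms by $B^{k+O(1)}$, so there are at most $zB^{O(2^r)}$ terms to evaluate for each seed.
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:sample}}

Let $\gamma=\gamma_0/8$. Give each $a\in I$ its own $2\log s$ coordinates in a $(2^{r+2}\log s,n^{-\delta})$-biased multiset $\Omega$. By repeating seeds we may assume $|\Omega|\ge2s$. Let $T(\omega)$ contain those $a$ whose coordinates all equal $1$, and set $\xi_a=\one[a\in T]-s^{-2}$. As a polynomial in its coordinates, $\xi_a$ has no constant term, and its coefficients have absolute sum at most $1$. So these variables are admissible, and Lemma~\ref{lem:cert} applies.

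Call $v$ \emph{bad} for $\omega$ if $b_v>s^{-3}$ or $\sum_ap_a(v)\xi_a>s^{-3}$. The last sum has second moment at most $2n^{-\delta}$. Hence $v$ is bad with probability at most $s^3n^{-\gamma_0}+2s^6n^{-\delta}\le1/(2s)$.

Discard the seeds that violate (c). Since $\Pr[a\in T]\le2/s^2$, at least half of the seeds remain. Color them with $|\Omega|/(2s)$ colors by Lemma~\ref{lem:color}, using for each $v$ the indicator of the seeds for which $v$ is bad. Take $s$ seeds $\omega_1,\dots,\omega_s$ from a largest color class. Every index is bad for only $n^{o(1)}$ of them.

Let $T_j=T(\omega_j)$, and let $U_j$ consist of the indices that are not bad for $\omega_j$. Then (b) and (c) hold. Writing $A=\sum_aA_a$, the certificate gives $\|s^2\sum_{a\in T_j}A_a[U_j]-A[U_j]\|\le1/s$. Also, $A-\frac1s\sum_jA[U_j]$ lies entrywise between $0$ and $(n^{o(1)}/s)A$. Averaging over $j$ proves (a).\qed

\section{The Cut Player: Proof of Theorem~\ref{thm:player}}\label{sec:player}

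For a Laplacian $L$ on $[N]$, let $\tau(t)=\tr(e^{-tL}-J)$ and $X_t=(e^{-tL}-J)/\tau(t)$. We deduce the theorem from two lemmas, which are proved afterwards.

\begin{lemma}\label{lem:sketch}
There are $\gamma>0$ and a finite set $\mathcal T\subset(0,1]$, depending only on $\delta$, for which the following holds. Let $L$ have $N^{1+O(\delta)}$ edges and degree at most $\log^2N$. With $N^{1+O(\delta)}$ work we can either certify that $\lambda_2(L)\ge\gamma\ln N$, or find $t\in\mathcal T$ with $\tau(t)\ge1/N$ and a list of $N^{O(\delta)}$ vectors $f_\omega\perp\one$ such that
\[
\E_\omega|f_\omega|^2=N,\qquad\sum_v\big(\E_\omega f_\omega(v)^4\big)^{1/2}\le2N,\qquad
\tr(X_t\Lambda)\ge\frac1N\E_\omega f_\omega^\top\Lambda f_\omega-o(1).
\]
The last bound holds uniformly for all Laplacians $\Lambda$ of degree at most $1$.
\end{lemma}

\begin{lemma}\label{lem:chain}
For every $c_0>0$ there are $\beta,c_2>0$ for which the following holds. Given $N^{O(\delta)}$ vectors $g_\omega\in[-1,1]^N$ with $\E_\omega\Var_v(g_\omega(v))\ge c_0$, one round of the game with $N^{O(\delta)}$ bisections and $N^{1+O(\delta)}$ work yields a Laplacian $\Lambda$ of degree at most $1$ such that
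\[
\E_\omega g_\omega^\top\Lambda g_\omega\ge c_2N,\qquad
\one_S^\top\Lambda\one_S\le2\sqrt{\log N}\max_M\partial_MS+o(1)|S|\quad\text{for all }S.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:player}]
Start with $L=0$, and let $H\ge32$ be a constant to be fixed later. In each iteration apply Lemma~\ref{lem:sketch}, and stop if it certifies the eigenvalue bound. Otherwise let $m_v=(\E f_\omega(v)^4)^{1/2}$ and $W=\{v:m_v>H\}$. Then $|W|\le2N/H\le N/5$.

\emph{Case 1: $\sum_{v\in W}\E f_\omega(v)^2\ge N/2$.} Match $W$ to the $|W|$ terminals outside $W$ with the smallest second moments. These moments sum to at most $N/8$. Let $\Lambda$ be the Laplacian of this \emph{fake} matching. By the triangle inequality, $\E f_\omega^\top\Lambda f_\omega\ge(\sqrt{N/2}-\sqrt{N/8})^2=N/8$. Outliers are treated in a similar way in \cite{OSV}.

\emph{Case 2: otherwise.} Let $\hat f_\omega$ be $f_\omega$ clipped to $[-H,H]$. As $f_\omega\perp\one$, we have $\E(\sum_{v\notin W}f_\omega(v))^2\le|W|N$. Therefore
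\[
\E\min_{x\in\R}\sum_{v\notin W}(f_\omega(v)-x)^2\ge\frac N2-\frac{|W|N}{N-|W|}\ge\frac N4,
\qquad
\E\sum_{v\notin W}(f_\omega(v)-\hat f_\omega(v))^2\le\sum_{v\notin W}\frac{m_v^2}{H^2}\le\frac N{16}.
\]
By the triangle inequality, $g_\omega=\hat f_\omega/H$ has mean variance at least $c_0=1/(16H^2)$. Take $\Lambda$ from Lemma~\ref{lem:chain}. Clipping does not increase differences, so $\E f_\omega^\top\Lambda f_\omega\ge c_2N$.

In both cases add $\Lambda$ to $L$. Since $e^{-t\Lambda}\preceq I-t\Lambda/4$ for $t\le1$, the Golden--Thompson inequality shows that $\tau(t)$ is multiplied by at most $1-\frac t4\tr(X_t\Lambda)$. No value of $\tau$ increases, and the selected value always lies in $[1/N,N]$. Hence there are $O(\log N)$ iterations, which also keeps the degree of $L$ below $\log^2N$. Moreover, Case 1 occurs at most $C_1\ln N$ times, where $C_1$ depends on $\mathcal T$ but \emph{not on $H$}.

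Let $k(v)$ be the number of fake edges at $v$. At the end, for $|S|\le3N/4$,
\[
\frac\gamma4|S|\ln N\le\one_S^\top L\one_S\le k(S)+O(\log N)\Big(\sqrt{\log N}\max_M\partial_MS+o(1)|S|\Big).
\]
This is the claimed inequality with $\kappa=8k/(\gamma\ln N)\le8C_1/\gamma$. Each fake matching covers at most $4N/H$ terminals, so $\kappa([N])\le32C_1N/(\gamma H)$. This is at most $N/32$ for large $H$.
\end{proof}

\subsection{Sketching the Heat Kernel: Proof of Lemma~\ref{lem:sketch}}

Let $P=e^{-tL/2}$ with $t\le1$. It is a Poisson mixture of powers of the stochastic matrix $I-L/\log^2N$, in which the powers above $\log^3N$ have weight $N^{-\omega(1)}$. So we can apply $P$ to a vector with negligible error. We can also approximate it by a sparse matrix using Corollary~\ref{cor:sparse}.

\begin{claim}\label{claim:factor}
There are $\gamma'\in(0,\delta]$ and an integer $k$, depending only on $\delta$, such that with $N^{1+O(\delta)}$ work we can compute a nonnegative matrix $Q$ with at most $N^\delta\tr P^2$ columns, $\|Q\|\le1$, and $\|QQ^\top-P^{2k}\|\le N^{-\gamma'}$.
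\end{claim}

\begin{proof}
We maintain a substochastic matrix $W$ with $N$ rows and $O(N)$ columns, each column having $O(N^\delta)$ nonzeros. The columns are partitioned into groups. For a group $a$, let $W_a$ be its submatrix, $p_a=W_a\one$, and $q_a=p_a/\sqrt{|a|}$. The matrix $Q$ has the columns $q_a$. It is $W$ times an isometry, so $\|Q\|\le1$. Initially $W=I$ and the groups are singletons.

Let $\gamma_1$ be the exponent in Corollary~\ref{cor:sparse}, and let $\nu=N^{-\gamma_1/4}$. A phase has three steps.

\emph{Step 1: Diffuse.} Replace $W$ by a sparse approximation of $PW$, with error $O(\nu^4)$. Call a group \emph{heavy} if now $|q_a|^2\ge\nu^3$, and \emph{light} otherwise. Each new $q_a$ is within $O(\nu^4)$ of $P$ times the old one, and $\|PQ\|_F^2\le\tr P^2$. So there are at most $4\nu^{-3}\tr P^2$ heavy groups.

\emph{Step 2: Flatten.} In each light group $a$, zero the rows $v$ with $p_a(v)>\nu$. Since $|p_a|^2<\nu^3|a|$, this removes weight at most $\nu^2|a|$ from the group. Spread the removed weight of each row evenly over the columns of the group. The resulting matrix has row sums at most $1$ and column sums at most $\nu^2$. Hence $Q$ changes by at most $\nu$ in norm.

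\emph{Step 3: Sample.} For each light group let $A_a=W_aY_aW_a^\top$, where $Y_a$ is a $\nu$-mixer. Then $A_a\one\le p_a\le\nu$. Apply Theorem~\ref{thm:sample}, with $\gamma_1/4$ in place of $\delta$ and with costs $1$ and $|a|$. Delete the light groups. For each $j$ and $a\in T_j$, create one new group consisting of $s$ copies of $W_a$, with the rows outside $U_j$ zeroed. This group contributes $s(q_aq_a^\top)[U_j]$ to $QQ^\top$.

By (b), the row sums of $W$ are now at most $1+1/s$. Note that $q_aq_a^\top=W_aJW_a^\top$. Replacing every $Y_a$ by $J$ changes each of the two sums in (a) by at most $\nu\|W\|^2=O(\nu)$, for the old and the new $W$ respectively. So this step changes $QQ^\top$ by $O(\nu)+N^{o(1)}/s$. Finally, divide $W$ by $1+1/s$.

Thus a phase replaces $QQ^\top$ by $PQQ^\top P$, up to an error $N^{-\Omega(1)}$. By (c), the number of columns of $W$ grows by a factor of at most $8$, and the number $g$ of groups becomes at most $8g/s+4\nu^{-3}\tr P^2$. As $s=N^{\Omega(1)}$ and $\tr P^2\ge1$, a fixed number $k$ of phases gives $g=O(\nu^{-3}\tr P^2)\le N^\delta\tr P^2$.
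\end{proof}

The error in the claim is additive. We look for a time scale at which it is also small in relative terms. Let $l=\lceil2/\gamma'\rceil+1$, and for $0\le i\le l$ set $t_i=(k+1)^{i-l}$ and $\theta_i=N^{1-i\gamma'/2}$. Then $N^{-\gamma'}\le\theta_l\le N^{-\gamma'/2}$. Let $\mathcal T=\{t_1,\dots,t_l\}$. We process $i=0,\dots,l-1$, maintaining $\tau(t_i)\le\theta_i$, which holds for $i=0$.

Apply the claim to $P=e^{-t_iL/2}$, and let $Y=(P-J)Q$. Since $\|P-J\|_F^2=\tau(t_i)$, the matrix $YY^\top$ differs from $e^{-t_{i+1}L}-J$ by at most $N^{-\gamma'}\theta_i=o(\theta_{i+1})$ in trace norm.

Let $w_v$ be the $\ell_1$-norm of the row $Y_v$. As $Q$ is nonnegative, $w\le(P+J)Q\one$. Hence $|w|^2\le4N^\delta(1+\theta_i)\le8N^{2\delta}\theta_{i+1}$. Compute $Y\omega$ for all seeds $\omega$ of a $(4,\rho)$-biased multiset with $\rho=N^{-6\delta}$, and let $F=\E(Y\omega)(Y\omega)^\top$. Expanding the products gives
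\[
|F_{uv}-(YY^\top)_{uv}|\le\rho w_uw_v,\qquad\E(Y\omega)_v^4\le3|Y_v|^4+\rho w_v^4.
\]
Therefore, if $\Lambda$ is the identity or a Laplacian of degree at most $1$,
\[
\tr(F\Lambda)=\tr\big((e^{-t_{i+1}L}-J)\Lambda\big)\pm o(\theta_{i+1}).
\]
Also $\sum_v(\E(Y\omega)_v^4)^{1/2}\le\sqrt3\tr F+o(\theta_{i+1})$.

If $\tr F>\theta_{i+1}/2$, return $t_{i+1}$ and the vectors $f_\omega=\sqrt{N/\tr F}\,Y\omega$. They have all the required properties. Otherwise $\tau(t_{i+1})\le\theta_{i+1}$, and we continue. If we never return, then $e^{-\lambda_2(L)}\le\tau(1)\le N^{-\gamma'/2}$, which is the certificate with $\gamma=\gamma'/2$.\qed

\subsection{Chaining the Matchings: Proof of Lemma~\ref{lem:chain}}

Let $d=\lceil\delta\log N\rceil$. Place the graph of Fact~\ref{fact:exp} on the indices $\omega$. It has $N^{O(\delta)}$ walks $\pi=(\omega_1,\dots,\omega_d)$, which we process in parallel. A walk defines the points $y_v=d^{-1/2}(g_{\omega_1}(v),\dots,g_{\omega_d}(v))$ in the unit ball.

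\paragraph{Step 1: Obtaining the Matchings.}
For $\sigma\in\{\pm1\}^d$, sort the terminals by $p(v)=\langle y_v,\sigma\rangle$, and present the bisection into the lower and the upper half. Let $M_\sigma$ be the response, directed upwards. We ask about only one of $\sigma$ and $-\sigma$, and let $M_{-\sigma}$ be the reverse of $M_\sigma$. Define
\[
\Gamma_\pi=\frac1N\E_\sigma\sum_{(u,v)\in M_\sigma}\langle y_v-y_u,\sigma\rangle\ge0.
\]
For a perfect matching, the sum equals the total distance of the values $p(v)$ from their median, which is at least $\frac N2\E_{u,v}|p(u)-p(v)|$. Khintchine's inequality gives $\E_\sigma|p(u)-p(v)|\ge|y_u-y_v|/\sqrt2\ge|y_u-y_v|^2/3$, and $\E_\pi\E_{u,v}|y_u-y_v|^2\ge2c_0$. The unmatched terminals reduce the sum by at most $\sqrt{\beta N}\,|p|$, whose mean is at most $\sqrt\beta N$. With $\beta=c_0^2/36$ we obtain $\E_\pi\Gamma_\pi\ge c_0/6$.

\paragraph{Step 2: A Stationary Walk.}
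Fix $\pi$. Let $\varphi_v(\sigma)$ be $1$ if $v$ is a head in $M_\sigma$, $-1$ if it is a tail, and $0$ otherwise. This function is odd, so its Fourier expansion $\sum_I\hat\varphi_v(I)\chi_I$ has no constant term. Put
\[
F_{v,i}=\sum_{I\ni i}\frac{\hat\varphi_v(I)}{|I|}\chi_I.
\]
Writing $\sigma^i$ for $\sigma$ with coordinate $i$ flipped, we have
\begin{equation}\label{eq:fourier}
\sum_iF_{v,i}=\varphi_v,\qquad F_{v,i}(\sigma^i)=-F_{v,i}(\sigma),\qquad\E_\sigma\sum_iF_{v,i}^2\le1.
\end{equation}
Moreover $|F_{v,i}|\le1$. Indeed, $F_{v,i}=\sigma_i\int_0^1T_xD_i\varphi_v\,dx$, where the discrete derivative $D_i\varphi_v$ is bounded by $1$, and the noise operator $T_x:\chi_I\mapsto x^{|I|}\chi_I$ is an averaging operator.

Let $h=1/(d+1)$, and define a Markov chain on $[N]\times\{\pm1\}^d$. From $(v,\sigma)$ it moves
\begin{itemize}
\item to $(w,\sigma)$ with probability $h$, if $(v,w)\in M_\sigma$;
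\item to $(v,\sigma^i)$ with probability $h\max\{F_{v,i}(\sigma),0\}$, for each $i$.
\end{itemize}
Otherwise it stays. By \eqref{eq:fourier}, the incoming minus the outgoing probability at a state is $h(\varphi_v-\sum_iF_{v,i})=0$. So the uniform distribution is stationary.

Run the chain $(v_t,\sigma_t)$ from this distribution. Let $\Delta_t=(\E|y_{v_t}-y_{v_0}|^2)^{1/2}$ and $\Psi_t=\E\langle y_{v_t}-y_{v_0},\sigma_t\rangle$. In each step, moves of the first kind increase $\Psi_t$ by exactly $h\Gamma_\pi$. By Cauchy--Schwarz and \eqref{eq:fourier}, moves of the second kind decrease it by at most $2h\Delta_t$. Also $\Psi_0=0$ and $\Psi_T\le\sqrt d\,\Delta_T$. For $T=\lceil\sqrt d/h\rceil$, it follows that
\[
\max_{t\le T}\Delta_t\ge\frac{hT\,\Gamma_\pi}{2hT+\sqrt d}\ge\frac{\Gamma_\pi}3.
\]
The matrix $D_t(u,v)=N\Pr[v_0=u,v_t=v]$ is doubly stochastic. A union bound over the steps gives $D_t(S,\ol S)\le hT\max_\sigma\partial_{M_\sigma}S$, and $hT\le2\sqrt{\log N}$.

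Apply Corollary~\ref{cor:sparse} to the powers of the transition matrix, and average out the directions. This gives substochastic matrices $\tilde D_t$ with $N^{1+O(\delta)}$ nonzeros and $\|\tilde D_t-D_t\|=o(1)$. Let $D^\pi$ be the one that maximizes $\sum\tilde D_t(u,v)|y_u-y_v|^2$. For $x\in[-1,1]^N$, expanding the square shows that $\sum(\tilde D_t-D_t)(u,v)(x_u-x_v)^2=o(N)$. Thus, with $c_1=c_0^2/400$,
\begin{equation}\label{eq:far}
\E_\pi\sum_{u,v}D^\pi(u,v)|y_u-y_v|^2\ge\big(\E_\pi\Gamma_\pi^2/9-o(1)\big)N\ge c_1N.
\end{equation}
Define $\Lambda$ by $x^\top\Lambda x=\frac12\E_\pi\sum D^\pi(u,v)(x_u-x_v)^2$. Its degree is at most $1$. Both $\tilde D_t(S,\ol S)$ and $\tilde D_t(\ol S,S)$ are at most $|S|-\tilde D_t(S,S)\le D_t(S,\ol S)+o(1)|S|$. This proves the second claim of the lemma.

\paragraph{Step 3: Undoing the Projection.}
Let $\dist(u,v)=(\E_\omega(g_\omega(u)-g_\omega(v))^2)^{1/2}$. The pairs in $D^\pi$ depend on $\pi$, so we must control the projections of all close pairs at once. By Fact~\ref{fact:exp}, there is a constant integer $j$ such that a fixed pair with $\dist(u,v)^2\le c_1/16$ has $|y_u-y_v|^2>c_1/8$ with probability $O(N^{-2/j})$. Let $r_0=\sqrt{c_1}/(4j)$.

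For the analysis only, we build a sparse cover as in \cite{AP}. Pick a remaining terminal $w$, and consider the balls around it among the remaining terminals. For some $0\le i<j$, the ball of radius $(i+1)r_0$ is at most $N^{1/j}$ times as large as the ball of radius $ir_0$. Record the pairs $(w,v)$ for $v$ in the larger ball, remove the smaller ball, and repeat. At most $N^{1+1/j}$ pairs are recorded, each at distance at most $jr_0$. If $\dist(u,v)\le r_0$, then $u$ and $v$ are recorded with a common center when the first of them is removed.

Call $v$ \emph{distorted} if $|y_w-y_v|^2>c_1/8$ for some recorded pair $(w,v)$. The cover does not depend on $\pi$, so the mean number of distorted terminals is $o(N)$. Two undistorted terminals within distance $r_0$ satisfy $|y_u-y_v|^2\le c_1/2$. Hence the pairs within distance $r_0$ contribute at most $(c_1/2+o(1))N$ to \eqref{eq:far}. As $|y_u-y_v|^2\le4$, the other pairs have mean weight at least $c_1N/10$. Therefore $\E_\omega g_\omega^\top\Lambda g_\omega\ge r_0^2c_1N/20$.\qed

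\section{The Algorithm for \BCut}\label{sec:main}

\subsection{Cutting or Trimming, Given an Approximator}

\begin{lemma}\label{lem:trim}
There are a constant $\beta'\in(0,1/4)$ and $\psi=\Omega(1/\sqrt{\log m})$ for which the following holds. Let $G$ have $m'=O(m)$ edges and vertices, let $\ell\ne0$, and suppose we are given a good approximator for $(G,\ell)$. With $m'\cdot m^{O(\delta)}$ work we can compute an $\ell$-fair partition $(R,U)$ such that either
\begin{itemize}
\item \textbf{(Balanced)} $\ell(R),\ell(U)\ge\beta'\ell(V)$; or
\item \textbf{(Trimmed)} $\ell(R)\le\ell(V)/4$ and $G[U]$ is a $(\psi,\ell)$-expander.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\beta$ and $C$ from Theorem~\ref{thm:player}, and set $\beta'=\beta/40$. Let $N'$ be a large constant times $m'$, and let $u=\ell(V)/N'$. Place $\lfloor\ell(v)/u\rfloor$ terminals at each vertex $v$, dropping one terminal if the total is odd. Their number $N$ satisfies $N'-m'-1\le N\le N'$. Run the cut player on these terminals.

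Given a bisection $(A,B)$, let $h(v)$ be $u$ times the number of terminals of $A$ at $v$, minus $u$ times the number of terminals of $B$ at $v$. Apply Corollary~\ref{cor:supply} with $\eta=\beta'$. If the partition satisfies (Balanced), return it.

Otherwise suppose that $\ell(R)<\beta'\ell(V)$; the other case is symmetric. The function $h-\dv f$ sums to zero, is at most $\beta'\ell$ on $U$, and is at most $4\ell$ on $R$. So its $\ell_1$-norm is at most $10\beta'\ell(V)$. Round $f/u$ towards zero on every edge. The divergence of this integral flow is within $10\beta'N'+2m'\le\beta N$ of $h/u$ in $\ell_1$-norm.

Match terminals of $A$ and $B$ that share a vertex, as far as possible. Then apply Lemma~\ref{lem:decomp}, and assign the remaining terminals of $A$ and $B$ to tails and heads of flow units at their vertices. Match the two terminals of each unit that received both. Every unmatched terminal is charged to a unit of the discrepancy above, so there are at most $\beta N$ of them. A vertex set $S$ separates at most $\partial S/u$ matched pairs.

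Suppose the game ends. Let $k(v)$ be $u$ times the sum of $\kappa$ over the terminals at $v$, plus the part of $\ell(v)$ not represented by terminals. Then $k\le C\ell$ and $k(V)\le\ell(V)/16$. With $a=C\sqrt{\log N}$, Theorem~\ref{thm:player} gives
\begin{equation}\label{eq:near}
\ell(X)\le k(X)+a\,\partial X\qquad\text{whenever }\ell(X)\le\ell(V)/2.
\end{equation}
Apply Corollary~\ref{cor:supply} once more, with $h=(k-\ell/2)/(2a)$ and $\eta=1/(8a)$. From $h(R)+\eta\ell(R)\ge0$ we get $\ell(R)\le4k(R)\le\ell(V)/4$. For $X\subseteq U$, inequality \eqref{eq:sink} reads
\[
k(X)+a\,c(X,R)\le2a\,c(X,U\setminus X)+\tfrac34\ell(X).
\]
If $\ell(X)\le\ell(U)/2$, then together with \eqref{eq:near} this gives $\ell(X)\le12a\,c(X,U\setminus X)$.
\end{proof}

\subsection{Constructing the Approximator}

The quality of the approximator affects the cost of Lemma~\ref{lem:trim}, but not its guarantee. This lets us follow the bottom-up construction of \cite{LRW}.

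\begin{lemma}\label{lem:approx}
For any $G$ and $\ell$, a good approximator for $(G,\ell)$ can be computed with $m^{1+O(\delta)}$ work.
\end{lemma}

\begin{proof}
It suffices to treat $\ell=0$. For general $\ell$, join each $v$ to a new vertex with capacity $\ell(v)$, construct an approximator for this graph, and complement the sets that contain the new vertex.

We build partitions $\mathcal P_0,\mathcal P_1,\dots$ of $V$, starting from the singletons. They need not be nested. Let $d_i(v)$ be the capacity of the edges at $v$ that are cut by $\mathcal P_i$. For a fixed $b=O(\log^2m)$ we ensure:
\begin{enumerate}
\item[(H1)] each part of $\mathcal P_{i+1}$ induces a $(1/b,d_i+d_{i+1})$-expander;
\item[(H2)] $d_{i+1}(X)\le b\,\partial X+d_i(X)/2$ for all $X\subseteq V$.
\end{enumerate}
Taking $X=V$ shows that $d_j=0$ for some $j=O(\log m)$. Iterating (H2) gives
\begin{equation}\label{eq:dom}
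d_j(X)\le2b\,\partial X+d_i(X)\qquad\text{for all }i\le j.
\end{equation}

\paragraph{From Partitions to an Approximator.}
Let $\mathcal F_j$ consist of the parts of $\mathcal P_j$ and, for each $i<j$, the \emph{cells} $C\cap C'$ with $C\in\mathcal P_i$ and $C'\in\mathcal P_{i+1}$. We show that it has quality $O((j+1)b^2)$ for $(G,d_j)$.

Fix $S$, and let $S_0=S$. For $i\ge1$, let $S_i$ be the union of the parts of $\mathcal P_i$ in which $S$ holds more than half of the weight $d_{i-1}+d_i$. By (H1), $(d_{i-1}+d_i)(S\triangle S_i)\le b\,\partial S$. An edge cut by $S_i$ but not by $S$ is cut by $\mathcal P_i$ and has an endpoint in $S\triangle S_i$. So $\partial S_i\le(1+b)\partial S$. It follows that $Y_i=S_i\triangle S_{i+1}$ satisfies $\partial Y_i+d_i(Y_i)=O(b)\,\partial S$. Now write
\[
\one_S=\one_{S_j}+\sum_{i<j}(\one_{S_i}-\one_{S_{i+1}}).
\]
The $i$th difference is a signed sum of the cells in $Y_i$. Their total cost is at most $(d_i+d_{i+1}+d_j)(Y_i)$, which is $O(b^2)\,\partial S$ by \eqref{eq:dom}. The parts that make up $S_j$ cost $2d_j(S_j)\le2d_j(S)+2b\,\partial S$. This proves the bound on the quality. When $d_j=0$, the family $\mathcal F_j$ is the required approximator.

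\paragraph{The Next Partition.}
Let $d=d_j$, and let $\varphi$ be a small constant divided by $\log m$. We refine a partition of $V$, which initially has one \emph{active} part. Let $e(v)$ be the capacity of the currently cut edges at $v$. In a round, apply Lemma~\ref{lem:trim} to $G[C]$ for all active parts $C$ in parallel, with $\ell=\varphi(d+e)$. Replace $C$ by the nonempty sets among $R$ and $U$. In the trimmed case $U$ becomes inactive. Parts of weight zero also become inactive, and they satisfy (H1) trivially. When no active part remains, we have $\mathcal P_{j+1}$.

The new cut in $C$ has capacity at most $4\varphi(d+e)(C)$. Hence the weight $d+e$ of an active child, including its new boundary, is at most $1-\beta'/2$ times that of $C$. So there are $O(\log m)$ rounds. We choose $\varphi$ so that their number is at most $1/(12\varphi)$.

By \eqref{eq:fair}, a round increases $e(X)$ by at most $2\partial X+4\varphi(d+e)(X)$, for every $X\subseteq V$. By induction, after $t$ rounds,
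\begin{equation}\label{eq:bdry}
e(X)\le3t\,\partial X+6t\varphi\,d(X).
\end{equation}
This proves (H2). For (H1), consider a cut of a trimmed part $U$, and let $X$ be its side of smaller $\ell$-weight. Then $\ell(X)\le c(X,U\setminus X)/\psi$. By \eqref{eq:fair}, the final value of $(d+e)(X)$ is at most $(1/(\varphi\psi)+2+4/\psi)\,c(X,U\setminus X)\le b\,c(X,U\setminus X)$.

It remains to supply the approximators for these calls. For $X\subseteq C$, the cost of $X$ in $(G[C],d+e)$ equals its cost $\|X\|_d$ in $G$. For $F\in\mathcal F_j$, \eqref{eq:bdry} gives $\|F\cap C\|_d\le\|F\|_d+e(F)=O(\log m)\|F\|_d$. Restricting representations to $C$ therefore shows that $\{F\cap C:F\in\mathcal F_j\}$ is a good approximator for $(G[C],d+e)$. Scaling the weights by $\varphi$ loses another factor $1/\varphi$. The parts are disjoint, so a round takes $m^{1+O(\delta)}$ work.
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:main}}

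Assume $\mu\neq0$, as the problem is otherwise trivial. Set $\ell=\phi\mu/\psi$, $A=V$ and $B=\emptyset$. While $\mu(B)<\mu(V)/3$, compute an approximator for $(G[A],\ell)$ by Lemma~\ref{lem:approx}, apply Lemma~\ref{lem:trim}, and move the lighter side from $A$ to $B$. Stop after a trimmed outcome.

A balanced outcome moves weight at least $\frac23\beta'\mu(V)$, so there are $O(1)$ iterations. By fairness, $c(A,B)\le4\ell(B)=(4/\psi)\phi\,\mu(B)$. Before the last move, $\mu(A)>2\mu(V)/3$, so at the end $\mu(A)\ge\mu(V)/3$. If also $\mu(B)\ge\mu(V)/3$, we are in the (Cut) case. Otherwise the last outcome was trimmed, $\mu(A)>2\mu(V)/3$, and $G[A]$ is a $(\psi,\ell)$-expander, that is, a $(\phi,\mu)$-expander.

The work is $m^{1+O(\delta)}$, and we take $\delta$ to be a small constant times $\epsilon$. The loops of the algorithm are nested to constant depth, and each has $\polylog m$ iterations. All seeds, walks, directions and parts are processed in parallel. Hence the depth is $\polylog m$.\qed

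\section{Applications of \BCut: Proof of Theorem~\ref{thm:apps}}\label{sec:apps}

\paragraph{Sparsest and Balanced Cuts.}
Run Theorem~\ref{thm:main} for all powers of two $\phi$ in a wide enough polynomial range, with $\mu=1$ or $\mu=\deg$. If $\mu(B)=0$, then $G$ is a $(\phi,\mu)$-expander. Otherwise $c(A,B)\le2\alpha\phi\min\{\mu(A),\mu(B)\}$. So the first $\phi$ above the optimal sparsity gives an $O(\alpha)$-approximation.

If $\mu(B)<\mu(V)/4$, then every $\frac13$-balanced cut splits the expander $G[A]$ into two sets of weight at least $\mu(V)/12$. Its capacity is thus at least $\phi\mu(V)/12$. So the first $\phi$ above $12\,\mathsf{OPT}/\mu(V)$ gives a $\frac14$-balanced cut of capacity $O(\alpha)\,\mathsf{OPT}$. In both problems, if the optimum is zero, then the smallest $\phi$ yields a cut with no edges.

\paragraph{Expander Decomposition.}
Apply Theorem~\ref{thm:main}, and recurse in parallel on the sides of positive weight that are not certified expanders. Their weight is at most $2/3$ of their parent's, so there are $O(\log m)$ levels. Each level cuts capacity at most $\alpha\phi\,\mu(V)$.

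\paragraph{Congestion Approximators and Maximum Flow.}
Lemma~\ref{lem:approx} with $\ell=0$ gives the approximator. Lemma~\ref{lem:fair}, with accuracy $\eta/2$ for $\eta\le1$, then gives a feasible flow and a cut whose values are within a factor $1+\eta$.\qed

\section{Open Problems}\label{sec:open}

The strongest natural form of Theorem~\ref{thm:main} would have work $\tO(m)$, and we do not reach it, even with a larger polylogarithmic factor. Nor do we obtain $O(\sqrt{\log m})$ with an absolute constant in $m^{1+o(1)}$ work. One obstacle to both is Lemma~\ref{lem:cert}, where the required accuracy is squared at each of $\Theta(1/\delta)$ levels. Making the constant in $\alpha$ polynomial in $1/\epsilon$ would be a first step.

\end{document}
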